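\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\pbp}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\real}{Re}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\begin{document}

\title[Singular solutions and the Osgood condition]{Singular solutions to the complex Monge-Amp\`ere equation and the Osgood condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq2$. We prove that all solutions to $\det(\pbp u)=1$ with modulus of continuity $\omega$ have locally integrable complex Hessian if and only if $\int_0^1dr/\omega(r)=\infty$. Lipschitz solutions lie in $W^{2,1}_{loc}$, while log-Lipschitz solutions need not. We also construct solutions with arbitrarily bad modulus of continuity, and with the least possible gradient integrability in each H\"older class. All the examples are entire.
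\end{abstract}
\maketitle

\section{Introduction}

Weak solutions of complex Monge-Amp\`ere equations can be defined through pluripotential theory \cite{BT} or through viscosity theory \cite{EGZ}. This note concerns the model equation
\begin{equation}\label{eq}
\det(\pbp u)=1
\end{equation}
on domains of $\C^n$, $n\geq2$. By a \emph{solution} we mean a continuous plurisubharmonic function satisfying \eqref{eq} in the pluripotential sense. Such a function is also a viscosity solution (see \cite[Section 2]{WW2}).

Plurisubharmonicity alone puts $\nabla u$ in $L^2_{loc}$ and makes $\pbp u$ a matrix of measures. Wang and Wang \cite{WW1} showed that the equation adds little to this. They found a solution on $\mathbb D\times\C^{n-1}$ which is not Dini continuous, and lies in no $W^{1,p}_{loc}$ with $p>2$ and no $W^{2,q}_{loc}$ with $q>1$. They asked whether the Hessian must be integrable, and later answered this negatively \cite{WW2}.

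We first determine exactly how much continuity makes the complex Hessian integrable.

\begin{theo}\label{main1}
Let $n\ge2$ and let $\omega$ be a modulus.
\begin{enumerate}
\item[(i)] If $\int_0^1dr/\omega(r)=\infty$, then every solution $u\in C^\omega_{loc}$ has $\pbp u\in L^1_{loc}$.
\item[(ii)] If $\int_0^1dr/\omega(r)<\infty$, then there is an entire solution $u\in C^\omega_{loc}(\C^n)$ such that the measure $\Delta u$ has a nonzero singular part.
\end{enumerate}
\end{theo}

Here a \emph{modulus} is a continuous, concave, strictly increasing function on $[0,\infty)$ with $\omega(0)=0$, and $u\in C^\omega_{loc}$ means that locally $|u(z)-u(z')|\le C\omega(|z-z'|)$. The divergence of the integral is Osgood's condition. Thus (i) applies to $r\log\frac1r$, and (ii) applies to $r(\log\frac1r)^{1+\eps}$. In particular, a solution with singular Laplacian can lie in $C^\alpha_{loc}$ for all $\alpha<1$.

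For the real Hessian, the threshold in the H\"older scale is the same, but Osgood's condition is no longer sufficient.

\begin{theo}\label{main2}
Let $n\geq 2$.
\begin{enumerate}
\item[(i)] Every locally Lipschitz solution lies in $W^{2,1}_{loc}$.
\item[(ii)] There is an entire solution with local modulus of continuity $O(r\log\frac1r)$ which is not in $W^{2,1}_{loc}$.
\end{enumerate}
\end{theo}

We do not determine the exact threshold for $W^{2,1}_{loc}$ between these two moduli. Our last result brings the statements of \cite{WW1} on continuity and on the gradient to their optimal form.

\begin{theo}\label{main3}
Let $n\geq 2$.
\begin{enumerate}
\item[(i)] For every modulus $\omega$ and every continuous $\Phi\geq0$ with $\Phi(t)/t^2\to\infty$ as $t\to\infty$, there is an entire solution $u$ with $u\notin C^\omega_{loc}$ and $\Phi(|\nabla u|)\notin L^1_{loc}$.
\item[(ii)] For every $\alpha\in(0,1)$ there is an entire solution in $C^\alpha_{loc}$ which is not in $W^{1,p_\alpha}_{loc}$, where $p_\alpha=\frac{2-\alpha}{1-\alpha}$. On the other hand, every subharmonic function in $C^\alpha_{loc}$ lies in $W^{1,p}_{loc}$ for $p<p_\alpha$.
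\end{enumerate}
The Laplacians of these solutions have nonzero singular parts.
\end{theo}

Earlier singular solutions are due to B\l ocki \cite{Bl} and He \cite{He}. The $C^\alpha$ examples of \cite{WW1} lie in $W^{1,p}_{loc}$ in the larger range $p<\frac2{1-\alpha}$. The closest work is \cite{WW2}. It contains a bounded discontinuous pluripotential solution, an entire solution outside $W^{2,1}_{loc}$, and a solution on the polydisc with singular Laplacian. The second of these is not Dini continuous. The Laplacian of the third dominates the middle-third Cantor measure in $z_1$, so its H\"older exponent cannot exceed $\log2/\log3$.

In the positive direction, solutions in $W^{2,p}_{loc}$ are smooth for $p>n(n-1)$ by B\l ocki and Dinew \cite{BD}, and for $p=n(n-1)$ by Wang, Wang and Zhou \cite{WWZ}. Hung, Liu and Trudinger \cite{HLT} proved a Pogorelov estimate under a gradient bound and zero boundary values. Our auxiliary Lemma \ref{contact} is a qualitative statement of the same kind. For the real Monge-Amp\`ere equation, Mooney \cite{M1,M2} proved that singular solutions lie in $W^{2,1}_{loc}$. His examples, regarded as functions of $\real z$, show that for $n\ge3$ the exponent $1$ in Theorem \ref{main2}(i) cannot be raised.

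Our examples are not explicit. As in \cite{M1}, we trap a solution along a Cantor set by means of a subsolution. The subsolution has the form $G(z_1)+p(z_1)|z_2|^2$ used in \cite{He,WW1}. The ideas of adding the potential of a Cantor measure and of pulling back by volume-preserving maps appear in \cite{WW2}. Here the Cantor set is built from circles, whose symmetry gives the sharp modulus, and the map parametrizes a Fatou-Bieberbach domain. The positive results come from the estimate $\nabla\log(w-u)\in L^1_{loc}$ for a plurisubharmonic envelope $w$ of $u$.

{\it Organization.} Section \ref{sec2} collects known results. Section \ref{sec3} contains all the examples. In Section \ref{sec4} we prove part (i) of Theorems \ref{main1} and \ref{main2}.

\section{Preliminary}\label{sec2}

We write $D(x,r)$ for discs in $\C$, $B_r$ for balls in $\C^n$, and $\rho_r$ for a standard radial mollifier at scale $r$. A \emph{subsolution} is a locally bounded plurisubharmonic function $v$ with $(dd^cv)^n\ge(dd^c|z|^2)^n$. We use freely the comparison principle, the Chern-Levine-Nirenberg inequality, the continuity of $(dd^c\,\cdot)^n$ under uniform limits, and the solvability of the Dirichlet problem on balls \cite{BT}.

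\begin{lem}[\cite{GLZ}]\label{sub}
A locally bounded plurisubharmonic function $v$ is a subsolution if and only if $a^{i\bar j}v_{i\bar j}\ge n$ as distributions for every constant positive Hermitian matrix $a$ with $\det a=1$.
\end{lem}

Hence subsolutions are preserved by convex combinations, mollification, maxima and regularized suprema, and they can be glued like subharmonic functions. For a smooth solution $v$, put
$$L_vf=v^{i\bar j}f_{i\bar j},\qquad |\p f|_v^2=v^{i\bar j}f_if_{\bar j}.$$
The matrix $(v^{i\bar j})=\cof(\pbp v)$ is divergence free, and for real $f$,
\begin{equation}\label{CS}
|\nabla f|^2\le\Delta v\,|\p f|_v^2 .
\end{equation}

\begin{lem}\label{known}
The following hold.
\begin{enumerate}
\item[(a)] On a closed ball, the problem $\det(\pbp v)=f$ with boundary value $\varphi$ has a smooth plurisubharmonic solution if $f>0$ and $\varphi$ are smooth \cite{CKNS}. If $\varphi=0$, then $|v|\le C\|f\|_{L^2}^{1/n}$ (Cheng-Yau, see \cite{CP}). If $f=1$, then $\Delta v\le C(1+\|\varphi\|_{C^2})$ on each compact subset of the open ball \cite{BT}.
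\item[(b)] There is $\delta_n>0$ such that a solution $v$ on $B_r$ with $|v-|z|^2-H|\le\delta_nr^2$ for some pluriharmonic $H$ is smooth on $B_{r/2}$, with $\Delta v\le C_n$ there \cite{Sa}.
\item[(c)] A smooth solution $v$ satisfies $L_v\log\Delta v\ge0$ \cite{Y}. If $\Delta v\le\Lambda$ on $B_r$, then $|\nabla\pbp v|\le\Lambda^{C_n}/r$ on $B_{r/2}$ (Calabi's estimate, see \cite{SW}).
\item[(d)] If $f$ is real and smooth, and $|\pbp f|\le\eps$ on $B_r$, then $|f-H|\le C_n\eps r^2$ on $B_{r/2}$ for some pluriharmonic $H$.
\end{enumerate}
\end{lem}

Part (d) is the usual local $\pbp$-lemma with bounds. We recall why the dependence on $\Lambda$ in (c) is polynomial. The eigenvalues of $\pbp v$ lie in $[\Lambda^{1-n},\Lambda]$. The squared norm $S$ of the Christoffel symbols of this Ricci-flat metric satisfies $|\p S|_v^2\le2S\,L_vS$ and $L_v\Delta v\ge\Lambda^{1-n}S$. So, for $r=1$ and a cutoff $\chi$, the maximum principle applies to $\chi^2S+\Lambda^{C}\Delta v$.

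\begin{lem}\label{FB}
There are a domain $\Omega\subset\C^2$ and a biholomorphism $\Pi:\C^2\to\Omega$ with $\det\Pi'=1$ such that
$$D(0,4)^2\subset\Omega\subset\{|z_2|<\max(|z_1|,16)\}.$$
\end{lem}

\begin{proof}
Let $\Omega$ be the basin of attraction of $0$ for the automorphism $T(z)=(z_2/2,\ z_1/2+z_2^2/8)$. The Jacobian of $T$ is constant, and the eigenvalues $\pm\frac12$ of $T'(0)$ satisfy $\max|\lambda_i|^2<\min|\lambda_i|$. Under these conditions $\Pi$ exists by Rosay and Rudin \cite[Theorem 9.1]{RR}. If $m=\max|z_i|$, then $\max|T_i(z)|\le m(\frac12+\frac m8)$, which gives the first inclusion. The set $\{|z_2|\ge\max(|z_1|,16)\}$ is mapped into itself, and $|T_2(z)|\ge\frac32|z_2|$ on it. This gives the second.
\end{proof}

If $U$ is a solution on $\Omega$, then
\begin{equation}\label{entire}
u(z)=U(\Pi(z_1,z_2))+|z_3|^2+\dots+|z_n|^2
\end{equation}
is an entire solution. It lies in the same classes $C^\omega_{loc}$ and $W^{k,p}_{loc}$ as $U$, and $\Delta u$ has a singular part if $\Delta U$ does. So it suffices to construct the examples on $\Omega$.

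\section{Entire solutions with optimal singularities}\label{sec3}

We first show that a solution can be made to follow a given subharmonic function near a thin set.

\begin{prop}\label{trap}
Let $K\subset\overline{D(0,2)}$ be a nonempty compact set of area zero, and let $d=\dist(\cdot,K)$. Let $g$ be subharmonic on $\C$, with $\Delta g\ge1/d$ on $\{0<d<\frac12\}$. Suppose that $|g(z)-g(z')|\le C\omega(|z-z'|)$ for $|z-z'|\le1$, where $\omega$ is a modulus. Then there are $\kappa>0$ and a solution $U\in C^\omega_{loc}(\Omega)$ such that, with $G=\kappa(g+|z_1|^2)$,
\begin{equation}\label{sandwich}
0\le U(z_1,z_2)-G(z_1)\le Cd(z_1)\quad\text{on }D(0,4)^2.
\end{equation}
\end{prop}

\begin{proof}
Put $R=2|z_1|+32$ and $W_t=\{|z_2|<R+t\}$. Then $|z_2|<R/2$ on $\Omega$.

{\it 1. A subsolution.} The regularized distance \cite[Chapter VI]{St} and a cutoff give a Lipschitz function $p(z_1)$ which is comparable to $\min(d,1)$, equals $1$ for $|z_1|\ge5$, and is smooth off $K$ with $|D^2p|\le C/p$. Let $v=G+p|z_2|^2$. Off $K\times\C$,
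$$v_{1\bar1}=G_{1\bar1}+p_{1\bar1}|z_2|^2,\qquad v_{1\bar2}=p_1z_2,\qquad v_{2\bar2}=p,$$
and $G_{1\bar1}\ge c\kappa/p$. On the part of $W_{10}$ where $|z_1|\le5$, the variable $z_2$ is bounded. So for large $\kappa$ we have $v_{1\bar1}\ge(1+|v_{1\bar2}|^2)/p$, and $v$ is a subsolution on $W_{10}\setminus(K\times\C)$.

Since $v\ge G$ with equality on $K\times\C$, the sub-mean value inequality on complex lines also holds at points of $K\times\C$. Thus $v$ is plurisubharmonic on $W_{10}$. As $K\times\C$ is a null set, $v$ is a subsolution on $W_{10}$ by Lemma \ref{sub}.

{\it 2. An envelope.} Let $\beta=3(\sup p)(R-|z_2|)_+^2$, and let $U$ be the largest subsolution on $W_{10}$ with $U\le v+\beta$. Then $U\geq v$, with equality outside $W_0$. The maximum principle on the discs $\{z_1\}\times D(0,R)$ gives
$$G\le U\le G+pR^2\quad\text{on }W_0 .$$
This proves \eqref{sandwich}. It also shows that $U<v+\beta$ on $\Omega$, since $R+|z_2|<3(R-|z_2|)$ there.

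{\it 3. Modulus of continuity.} We adapt the translation argument of Walsh \cite{Wa}. Let $h\in\C^2$ with $0<s=|h|\le\frac12$. Put $q=\kappa|z_1|^2+|z_2|^2$, and let $\ell(z)=q(z+h)-q(z)$, an affine function. As $v-q=\kappa g+(p-1)|z_2|^2$, we have
$$v(z+h)-\ell(z)\le v(z)+C\omega(s)\quad\text{on }W_5.$$
Since $\sqrt\beta$ is Lipschitz, we also have
$$(1-s)\beta(z+h)\le(1-s)\big(\sqrt{\beta(z)}+Cs\big)^2\le\beta(z)+C^2s.$$
Hence, for a large constant $C_1$, the subsolution
$$\tilde U(z)=(1-s)U(z+h)+sv(z+h)-\ell(z)-C_1\omega(s)$$
satisfies $\tilde U\le v+\beta$ on $W_5$. In particular $\tilde U\le U$ on $W_5\setminus W_0$. So $\max(U,\tilde U)$, extended by $U$, is a competitor in the definition of $U$, and $\tilde U\le U$ on $W_5$. This gives
$$U(z+h)-U(z)\le s\beta(z+h)+\ell(z)+C_1\omega(s),$$
and therefore $U\in C^\omega_{loc}(\Omega)$.

{\it 4. Verification of the equation.} Each point of $\Omega$ is the center of a ball $B$ with $\max_{\overline B}U<\min_{\overline B}(v+\beta)$. The solution on $B$ with boundary value $U$ lies between $U$ and $\max_{\overline B}U$. Extended by $U$, it is a competitor, so it equals $U$.
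\end{proof}

Next we construct $K$. Fix $A\ge10$ and integers $N_j\ge3$, $j\geq1$. Put $r_0=M_0=1$ and
$$r_j=\frac{r_{j-1}}{AN_j},\qquad M_j=N_1\cdots N_j,\qquad\text{so that}\quad M_jr_j=A^{-j}.$$
Let $X_0=\{0\}$ and $X_j=\{x+r_{j-1}\xi:\ x\in X_{j-1},\ \xi^{N_j}=1\}$. By induction, $X_j$ consists of $M_j$ points at mutual distance at least $40r_j$. The sets $K_j=\bigcup_{x\in X_j}\overline{D(x,2r_j)}$ decrease to a compact set $K$ of area zero, which lies within $1.1r_j$ of $X_j$. Consequently,
\begin{equation}\label{dist}
4d(z)\ge\big||z-x|-r_j\big|+r_{j+1}\quad\text{on }\overline{D(x,2r_j)}\setminus K_{j+1},\quad x\in X_j.
\end{equation}
Let $\nu_j$ be the measure on $K_j$ whose density on $D(x,2r_j)$ is $4$ divided by the right side of \eqref{dist}. Its mass is $2\pi\eps_j$, where
$$\eps_j=8A^{-j}\log(1+AN_{j+1}).$$
Define the subharmonic functions
$$V_j=\frac1{2\pi}\log|\cdot|*\nu_j,\qquad P_j(z)=\frac1{M_j}\sum_{x\in X_j}\log\max(|z-x|,r_j).$$
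We say that a Lipschitz function $f$ on $\C$ has \emph{level $j$} if $|f|\le C/M_j$ and $|\nabla f|\le CA^j$, with $C$ depending only on $A$.

\begin{lem}\label{pot}
The functions $P_j-P_{j-1}$ and $V_j/\eps_j-P_j$ have level $j$.
\end{lem}

\begin{proof}
With $N=N_j$, we have $P_j-P_{j-1}=M_j^{-1}\sum_{x\in X_{j-1}}E\big(\frac{z-x}{r_{j-1}}\big)$, where
$$E(\zeta)=\sum_{\xi^N=1}\log\max\Big(|\zeta-\xi|,\frac1{AN}\Big)-N\log^+|\zeta|.$$
Outside the discs $D(\xi,\frac1{AN})$ we have $E=\log|1-\zeta^{\pm N}|$, with the sign chosen so that $|\zeta^{\pm N}|\le1$, and there $|1-\zeta^{\pm N}|\ge c(A)>0$. Inside such a disc,
$$E=\log\Big|\frac{\zeta^N-1}{N(\zeta-\xi)}\Big|-\log A-N\log^+|\zeta|.$$
The quotient has modulus between $\frac12$ and $2$ on the doubled disc. In both cases we obtain
$$|E|+N^{-1}|\nabla E|\le C(1+|\zeta|)^{-3}.$$
Summing over the separated set $X_{j-1}$ proves the first claim.

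By radial symmetry, $V_j/\eps_j-P_j$ vanishes off $K_j$ and is radial on each disc $D(x,2r_j)$. For $t\le2r_j$ we have $\nu_j(D(x,t))\le2\pi t\,\eps_jA^j$. So the gradient of $V_j/\eps_j-P_j$ is at most $2A^j$, and the second claim follows.
\end{proof}

Thus $P_j$ converges uniformly to a subharmonic function $P_\infty$. The measure $\Delta P_\infty$ is carried by $K$ and gives mass $2\pi/M_j$ to each disc of $K_j$. A function of level $i$ has increments at most $CA^i\min(r,r_i)$ over distance $r$, and $A^ir_i=1/M_i$ decays geometrically. Summing over $i\le j$, we find for $f=P_j$ $(j\le\infty)$, for $f=V_j/\eps_j$, and for any $f$ of level $j$, that
\begin{equation}\label{mod}
|f(z)-f(z')|\le CA^{\min(j,k)}|z-z'|\quad\text{if }r_k\le|z-z'|\le r_{k-1}.
\end{equation}

In all the examples we will have $\sum\eps_j<\infty$. Then $V=\sum_{j\ge0}V_j$ converges locally uniformly. By \eqref{dist}, $\Delta V\ge1/d$ on $K_0\setminus K$, a set which contains $\{0<d<\frac12\}$. In particular $1/d\in L^1(K_0)$.

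\begin{proof}[Proof of Theorem \ref{main1}(ii)]
{\it 1. Choice of parameters.} The function $\omega(r)/r$ is nonincreasing and, by hypothesis, unbounded. Take
$$A=10,\qquad s_j=\sup\{r\le1:\ \omega(r)\ge A^jr\}>0,\qquad N_j=\lceil3/s_j\rceil .$$
Then
$$\sum_jA^{-j}\log\frac1{s_j}=\int_0^1\sum_{j:\,s_j<r}A^{-j}\,\frac{dr}r\le2\int_0^1\frac{dr}{\omega(r)}<\infty,$$
so $\sum\eps_j<\infty$. For $k\geq 2$ we have $r_{k-1}\le s_{k-1}$, and hence $A^kr\le A\omega(r)$ for $r\le r_{k-1}$. By \eqref{mod}, Proposition \ref{trap} applies to $g=V+P_\infty$. It gives a solution $U\in C^\omega_{loc}(\Omega)$.

{\it 2. The singular part.} Let $\chi\in C_c^\infty(D(0,3))$ equal $1$ on $D(0,2)$, and put $\chi_j=\sum_{x\in X_j}\chi(\frac{z_1-x}{r_j})$. These functions converge boundedly to the indicator function of $K$. For $|z_2|<4$, \eqref{sandwich} gives
$$\Big|\int_\C\big(U(\cdot,z_2)-G\big)\Delta\chi_j\Big|\le CM_jr_j\to0 .$$
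So $\Delta U(\cdot,z_2)$ and $\Delta G$ give the same mass to $K$, and this mass is at least $2\pi\kappa$. Hence $\Delta U$ charges the null set $K\times D(0,4)$.
\end{proof}

Step 2 applies whenever $\Delta g\ge\Delta P_\infty$. It also applies to the part of $K$ in any one disc of $K_j$.

\begin{proof}[Proof of Theorem \ref{main2}(ii)]
Take $A=10$ and $N_j=2^{5^j}$. Then $\eps_j$ is comparable to $2^{-j}$.

{\it 1. A family of log-Lipschitz functions.} By a theorem of Paley (see \cite{Fo}), any $b\in\ell^2$ is the sequence of Taylor coefficients of orders $0,1,2,4,8,\dots$ of a holomorphic function on $\mathbb D$ bounded by $C\|b\|_{\ell^2}$. Put $m=5^j$. We obtain a holomorphic $F_j$ with $F_j(0)=0$ and $|F_j'(\zeta)|\le|\zeta|^2$, such that the coefficient of $\zeta^{2^l}$ in $F_j'$ is $cm^{-1/2}$ for $1\le l\le m$. On each circle with $2^{-l-1}\le1-|\zeta|\le2^{-l}$, Cauchy's formula shows that the mean of $|F_j''|$ is at least $c2^lm^{-1/2}$. Hence
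\begin{equation}\label{paley}
\int_{\{2^{-m-1}\le1-|\zeta|\le1/2\}}|F_j''|\ge c\,5^{j/2}.
\end{equation}

Let $y_j(\zeta)=\real F_j(\zeta)$ for $|\zeta|\le1$ and $y_j(\zeta)=\real F_j(1/\bar\zeta)$ for $|\zeta|\ge1$. Then $|y_j|+|\nabla y_j|\le C(1+|\zeta|)^{-3}$. Moreover $y_j$ is harmonic off the unit circle and $|\nabla y_j|\le1$, so $2\log^+|\zeta|\pm y_j$ are subharmonic. For real $t$ in the unit ball of $\ell^\infty$, put
$$Y_j=\frac{\eps_j}{M_j}\sum_{x\in X_j}y_j\Big(\frac{z-x}{r_j}\Big),\qquad g_t=V+\sum_j(2\eps_jP_j+t_jY_j).$$
Then $\Delta g_t\ge\Delta V$, and $Y_j/\eps_j$ has level $j$. For $k\geq2$,
$$\sum_j\eps_jA^{\min(j,k)}\le C5^k\le C\log(1/r_{k-1}).$$
So $g_t$ is log-Lipschitz by \eqref{mod}.

{\it 2. Choice of $t$.} For $f$ continuous on $\overline{D(0,3)}$, define
$$[f]=\int_{K_0\setminus K}\big|(f*\p_z^2\rho_{d(z)/4})(z)\big|\in[0,\infty].$$
This is a seminorm, and by Fatou's lemma it is lower semicontinuous under uniform convergence. Since $d$ is comparable to $d(z)$ on $D(z,d(z)/4)$, we have
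\begin{equation}\label{semi}
[f]\le C\|D^2f\|_{L^1(D(0,3))},\qquad [f]\le C\int_{K_0}\frac1d<\infty\quad\text{if }|f|\le d.
\end{equation}

Let $z=x+r_j\zeta$, with $x\in X_j$ and $\zeta$ in the annulus of \eqref{paley}. Then
$$d(z)\le(1-|\zeta|+4/N_{j+1})r_j\le2(1-|\zeta|)r_j.$$
So $Y_j$ is harmonic on $D(z,d(z)/4)$, and the integrand of $[Y_j]$ at $z$ is
$$|\p_z^2Y_j(z)|=\frac{\eps_j}{M_jr_j^2}\Big|\frac12F_j''(\zeta)+O(1)\Big|.$$
Therefore $[Y_j]\ge2^{-j}(c5^{j/2}-C)\to\infty$. A finite lower semicontinuous seminorm on a Banach space is bounded. So there is $t$ in the unit ball of $\ell^\infty$ with $[\sum t_jY_j]=\infty$. Replacing $t$ by $-t$ if necessary, we get $[g_t]=\infty$.

{\it 3. Regularity of $U$.} Proposition \ref{trap} with $g=g_t$ gives a locally log-Lipschitz solution $U$. By \eqref{sandwich} and \eqref{semi}, $[U(\cdot,z_2)]=\infty$ for every $|z_2|<4$. So none of these slices is in $W^{2,1}(D(0,3))$, and $U\notin W^{2,1}_{loc}$.
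\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
For $x\in X_j$ and $|z_2|\le1$, let $\mu(t)$ be the mean of $U(\cdot,z_2)$ on $\p D(x,t)$. It is convex in $\log t$. For almost every $t$, the mass of $\Delta U(\cdot,z_2)$ in $D(x,t)$ is $2\pi t\mu'(t)$, and the mean of $|\nabla_{z_1} U|$ on the circle is at least $\mu'(t)$.

{\it 1. Proof of {\rm(i)}.} Take $A=10$ and $N_j=3$. Choose $j_i\ge i$ such that $\omega(r_{j_i})\le4^{-i}$ and $\Phi(t)\ge8^it^2$ for $t\ge j_i$. Put
$$Q_j=\frac1{M_j}\sum_{x\in X_j}\log\max(|z-x|,r_je^{-M_j}),\qquad g=V+P_\infty+\sum_{i\ge1}2^{-i}Q_{j_i}.$$
As $|Q_j-P_j|\le1$, the function $g$ is uniformly continuous. So Proposition \ref{trap} applies with some modulus.

Let $j=j_i$ with $i$ large, and let $r_je^{1-M_j}\le t\le r_j$. By convexity and \eqref{sandwich},
$$t\mu'(t)\ge\mu(t)-\mu(t/e)\ge\frac{\kappa2^{-i}}{M_j}-Cr_j\ge\frac{\kappa2^{-i-1}}{M_j}.$$
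Adding $M_j$ of these increments, we see that $U(\cdot,z_2)$ oscillates by at least $\kappa2^{-i-1}$ on $\overline{D(x,r_j)}$. Hence $U\notin C^\omega_{loc}$.

Moreover, the mean of $|\nabla U|$ on $\p D(x,t)$ is at least $\lambda=\kappa2^{-i-1}/(M_jt)\ge c5^j$. So the mean of $|\nabla U|^2\mathbf 1_{\{|\nabla U|\ge\lambda/2\}}$ is at least $\lambda^2/4$. Integrating in $t$ and $z_2$ and summing over $x$, we obtain, on a fixed compact set,
$$\int_{\{|\nabla U|\ge c5^{j_i}\}}|\nabla U|^2\ge c4^{-i}.$$
The function $u$ in \eqref{entire} satisfies the same bound with another $c$. Thus $\int\Phi(|\nabla u|)\ge c2^i$ on a fixed compact set, for all large $i$.

{\it 2. The example in {\rm(ii)}.} Take $N_j=N$ so large that $A=N^{1/\alpha-1}\ge10$. Then $M_j=r_j^{-\alpha}$ and $A^j=r_j^{\alpha-1}$. By \eqref{mod}, Proposition \ref{trap} applies to $g=V+P_\infty$ with $\omega=r^\alpha$. By the remark following the proof of Theorem \ref{main1}(ii), we have $t\mu'(t)\ge\kappa/M_j$ for $2r_j<t<3r_j$. By Jensen's inequality, the integral of $|\nabla U(\cdot,z_2)|^{p_\alpha}$ over these $M_j$ annuli is at least $cM_jr_j^2A^{jp_\alpha}=c$. The annuli belonging to different $j$ are disjoint, so $U\notin W^{1,p_\alpha}_{loc}$.

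{\it 3. Optimality of $p_\alpha$.} Let $f\in C^\alpha_{loc}$ be subharmonic, and put $Z_r=\nabla f*(\rho_r-\rho_{2r})$. Locally $|Z_r|\le Cr^{\alpha-1}$. The radial function $\rho_1-\rho_2$ has mean zero, so it is the Laplacian of a test function. Since $\Delta f$ is a measure, this gives $\|Z_r\|_{L^1}\le Cr$ locally. Hence $\|Z_r\|_{L^p}^p\le Cr^{1-(1-\alpha)(p-1)}$. For $p<p_\alpha$ the exponent is positive, and summing over dyadic $r$ gives $\nabla f\in L^p_{loc}$.
\end{proof}

\section{Integrability of the Hessian under the Osgood condition}\label{sec4}

Throughout this section $\int_0^1dr/\omega(r)=\infty$. The statements to be proved are local. After scaling, we may assume that $u$ is a solution of class $C^\omega$ near $\overline{B_4}$, and prove them on $B_{1/4}$. Let $\Sigma\subset B_4$ be the relatively closed set of points near which $u$ is not smooth.

Fix $0\le\beta\in C_c^\infty(B_2)$ with $\beta>\operatorname{osc}_{B_4}u$ on $B_1$. Let $w$ be the largest plurisubharmonic function on $B_4$ with $w\le u+\beta$, and put
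$$\psi=w-u.$$
Then $0\le\psi\le\beta$. For small $h$ we have $w(\cdot+h)-C\omega(|h|)\le u+\beta$ on $B_3$. Gluing as in Step 3 of Proposition \ref{trap} shows that $\psi\in C^\omega$. By the maximum principle, $w\le\sup u<u+\beta$ on $B_1$. As in Step 4 there, it follows that $(dd^cw)^n=0$ on $B_1$.

\begin{lem}\label{contact}
The function $\psi$ vanishes on $\Sigma$.
\end{lem}

\begin{proof}
Osgood's condition gives a sequence of numbers $h\to0$ with $\omega(h)\le\sqrt h$. All limits below are taken along it. Let $v_h$ be the smooth solution on $B_3$ with boundary value $u*\rho_h$. By comparison and Lemma \ref{known}(a), for small $h$,
\begin{equation}\label{approx}
|v_h-u|\le C\sqrt h\ \text{ on }B_3,\qquad\Delta v_h\le h^{-3}\ \text{ on }\overline{B_2}.
\end{equation}

{\it 1. Regular points.} Near a point of $B_3\setminus\Sigma$, after a complex affine change of determinant one, $u=|z|^2+H+O(|z|^3)$ with $H$ pluriharmonic. So Lemma \ref{known}(b) applies to $v_h$ on a fixed small ball, for all small $h$. Hence $\Delta v_h$ stays bounded on compact subsets of $B_3\setminus\Sigma$.

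{\it 2. Singular points.} We claim that there is $a=a(n)>0$ such that, for $z_0\in\Sigma\cap B_2$ and small $h$,
\begin{equation}\label{gap}
\sup_{|z-z_0|<h^a}\Delta v_h>h^{-a}.
\end{equation}
Suppose that \eqref{gap} fails, and put $\Lambda=h^{-a}$. Make a complex affine change of determinant one so that $z_0=0$ and $\pbp v_h(0)=I$. Its linear part and the inverse are bounded by $\Lambda^n$. By Lemma \ref{known}(c), there is $b=b(n)$ such that $|\nabla\pbp v_h|\le\Lambda^b$ on $B_{\Lambda^{-b}}$. Take $r=\Lambda^{-b-1}$. By Lemma \ref{known}(d) and \eqref{approx},
$$\big|u-|z|^2-H\big|\le C\Lambda^{-1}r^2+C\sqrt h\quad\text{on }B_{r/2}$$
for some pluriharmonic $H$. If $a(b+1)<\frac14$, the right side is $o(r^2)$. Then $u$ is smooth near $z_0$ by Lemma \ref{known}(b), a contradiction.

{\it 3. The maximum principle.} Suppose that $m=\max_\Sigma\psi>0$, attained at $z_0\in B_2$. Let
$$E=\{z\in B_2:\ \Delta v_h>h^{-a/2}\}.$$
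Since $\int_{B_2}\Delta v_h\le C$, the volume of $\overline E$ tends to $0$. We use an auxiliary Monge-Amp\`ere equation, in the spirit of \cite{GPT}. Choose a smooth $f>0$ on $\overline{B_3}$ with $f\ge1$ on $E$ and $\|f\|_{L^2}\to0$. Solve $\det(\pbp\varphi)=f$ on $B_3$ with zero boundary value. Then $\varphi\to0$ uniformly by Lemma \ref{known}(a), and $L_{v_h}\varphi\ge nf^{1/n}\ge n=L_{v_h}v_h$ on $E$. By Lemma \ref{known}(c), the function
$$Z=w-v_h+\varphi+\frac m3\cdot\frac{\log(h^{a/2}\Delta v_h)}{\log(1/h)}$$
satisfies $L_{v_h}Z\ge0$ on $E$. Approximating $w$ by its mollifications, we get $\sup_EZ\le\max_{\p E}Z$.

On $\p E\cap\p B_2$ we have $\psi=0$, so $Z\le m+o(1)$ by \eqref{approx}. On $\p E\cap B_2$ the last term of $Z$ vanishes, and by Step 1 this set lies within distance $o(1)$ of $\Sigma$. So $Z\le m+o(1)$ there too. But \eqref{gap} gives a point of $E$, at distance less than $h^a$ from $z_0$, where $Z\ge m+\frac{ma}6-o(1)$. This is a contradiction.
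\end{proof}

The next estimate is a logarithmic Caccioppoli inequality for $\psi$.

\begin{lem}\label{log}
We have $\psi>0$ almost everywhere in $B_{1/2}$, and
$$\int_{B_{1/2}\cap\{\psi>0\}}\Big(\frac1\psi+\frac{|\p\psi|_u^2}{\psi^2}+\frac{|\nabla\psi|}\psi\Big)<\infty .$$
\end{lem}

\begin{proof}
Let a subscript $r$ denote convolution with $\rho_r$, and put
$$(a^{i\bar j})=\int_0^1\cof\big((1-t)\pbp u_r+t\,\pbp w_r\big)\,dt\ \ge\ \frac1n\cof(\pbp u_r).$$
This matrix is divergence free. By the Chern-Levine-Nirenberg inequality it is bounded in $L^1(B_1)$, uniformly in $r$. Since $u_r$ is a subsolution,
$$a^{i\bar j}(\psi_r)_{i\bar j}=\det(\pbp w_r)-\det(\pbp u_r)\le\det(\pbp w_r)-1 .$$
Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, and let $\delta>0$. Multiply by $\chi^2/(\psi_r+\delta)$, integrate by parts, and use Young's inequality. This gives
\begin{multline*}
\int\chi^2\Big(\frac1{\psi_r+\delta}+\frac{a^{i\bar j}(\psi_r)_i(\psi_r)_{\bar j}}{2(\psi_r+\delta)^2}\Big)\\
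\le2\int a^{i\bar j}\chi_i\chi_{\bar j}+\frac1\delta\int\chi^2\det(\pbp w_r).
\end{multline*}
As $r\to0$, the last term tends to $0$, because $(dd^cw)^n=0$ on $B_1$. Since $\psi\in W^{1,2}_{loc}$, we have $\nabla\psi_r\to\nabla\psi$ almost everywhere. By Lemma \ref{contact}, $\cof(\pbp u_r)\to(u^{i\bar j})$ on $\{\psi>0\}$. Let $r\to0$ and then $\delta\to0$. Fatou's lemma shows that $\psi>0$ almost everywhere in $B_{1/2}$ and that the first two terms in the statement are integrable. The third is then integrable by \eqref{CS} and the Cauchy-Schwarz inequality, since $\Delta u$ has finite mass on $B_1$.
\end{proof}

Define the cutoff functions $\eta_k=\min\{1,(2^k\psi-1)_+\}$. They vanish on $\{\psi\le2^{-k}\}$, and $1-\eta_k\le2^{1-k}/\psi$. Their gradients vanish outside the disjoint sets $\{2^{-k}<\psi<2^{1-k}\}$, on which $\nabla\eta_k=2^k\nabla\psi$ and $2^k\le2/\psi$. Lemma \ref{log} therefore gives
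\begin{equation}\label{sum}
\sum_kI_k<\infty,\qquad\text{where}\quad I_k=\int_{B_{1/2}}\big(|\nabla\eta_k|+1-\eta_k\big).
\end{equation}
From now on, $0\le\chi\in C_c^\infty(B_{1/2})$ equals $1$ on $B_{1/3}$.

\begin{proof}[Proof of Theorem \ref{main1}(i)]
Multiplying $\omega$ by a constant, we may assume that it is a modulus of continuity of $\psi$. For large $k$, define $s_k$ by $\omega(s_k)=2^{-k}$. Then $|\nabla(u*\rho_{s_k})|\le C2^{-k}/s_k$. By Lemma \ref{contact}, $\chi(1-\eta_k)=1$ on the $s_k$-neighborhood of $\Sigma\cap B_{1/4}$. So the mass $m$ of $\Delta u$ on $\Sigma\cap B_{1/4}$ satisfies
\begin{align*}
m&\le\int\chi(1-\eta_k)\,\Delta(u*\rho_{s_k})\\
&=-\int\nabla\big(\chi(1-\eta_k)\big)\cdot\nabla(u*\rho_{s_k})\le\frac{CI_k}{2^ks_k}.
\end{align*}
By \eqref{sum}, $\sum_k m\,2^ks_k<\infty$. On the other hand,
$$\sum_k2^{k+1}s_k\ge\sum_k\int_{s_{k+1}}^{s_k}\frac{dr}{\omega(r)}=\infty .$$
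Hence $m=0$. As $u$ is smooth off $\Sigma$, the measure $\Delta u$ is absolutely continuous on $B_{1/4}$. So are the measures $u_{i\bar j}$, which it dominates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(i)]
Now $\omega(r)=r$. Let $f$ be a real first partial derivative of $u$. It is bounded, and $L_uf=0$ on $\{\psi>0\}$. The function $\zeta_k=\chi\eta_k$ is Lipschitz and compactly supported in $\{\psi>0\}$. Testing the equation with $\zeta_k^2f$ gives
\begin{align*}
\int\zeta_k^2|\p f|_u^2&\le4\|f\|_\infty^2\int|\p\zeta_k|_u^2\\
&\le C\int_{B_{1/2}\cap\{\psi>0\}}\Big(\sum_iu^{i\bar i}+\frac{|\p\psi|_u^2}{\psi^2}\Big).
\end{align*}
The right side is finite by the Chern-Levine-Nirenberg inequality and Lemma \ref{log}. Letting $k\to\infty$ and using \eqref{CS}, we find that $\chi|\nabla f|$ is integrable on $\{\psi>0\}$. By \eqref{sum}, $\zeta_kf\to\chi f$ in $L^1$, and
$$\nabla(\zeta_kf)=\eta_k\nabla(\chi f)+\chi f\,\nabla\eta_k$$
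converges in $L^1$. Thus $\chi f\in W^{1,1}$, and $u\in W^{2,1}(B_{1/4})$.
\end{proof}

\end{document}
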